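\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\op}{\operatorname}
\newcommand{\SO}{\op{SO}}
\newcommand{\Ad}{\op{Ad}}
\newcommand{\Comm}{\op{Comm}}
\newcommand{\dist}{\op{dist}}
\newcommand{\gr}{\op{gr}}
\newcommand{\ba}{\backslash}
\newcommand{\Ga}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\E}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\bH}{\mathbb H}
\newcommand{\bS}{\mathbb S}
\newcommand{\bP}{\mathbb P}
\newcommand{\bK}{\mathbb K}
\newcommand{\br}{\mathbb R}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\sm}{\mathsf m}
\newcommand{\sfb}{\mathsf b}
\newcommand{\bt}{\mathbf t}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

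\title[The exceptional set in the orbit closure theorem]{The exceptional set in Benoist-Quint's orbit closure theorem for $\SO(d,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Delta$ be a non-arithmetic lattice in $G=\SO^\circ(d,1)$. We show that the number of points of $\Delta\ba G$ with a non-dense $\Ga$-orbit is bounded uniformly over all discrete subgroups $\Ga<G$ of critical exponent at least $\delta_0$, whenever $\delta_0>\max\{d-2,(d-1)/2\}$. This threshold is sharp for $d\ge3$. We also show that for every non-elementary subgroup $\Ga$, Zariski dense or not, the non-dense orbits form a closed null set made of finitely many explicit pieces.
\end{abstract}

\maketitle

\section{Introduction}
Let $G=\SO^\circ(d,1)$, $d\ge2$, and let $X=\Delta\ba G$ for a lattice $\Delta<G$. A subgroup $\Ga<G$ acts on $X$ on the right, and we call
$$\E(\Ga):=\{x\in X: x\Ga\text{ is not dense in }X\}$$
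its exceptional set. For Zariski dense $\Ga$, Benoist and Quint proved that every orbit in $\E(\Ga)$ is finite \cite{BQ1}. Lee and Oh found a topological proof for cocompact $\Delta$ \cite{LO}.

We study how large $\E(\Ga)$ can be. If $\Ga$ is unbounded, a non-dense orbit closure has measure zero by Moore's ergodicity theorem. Hence $\Delta g\in\E(\Ga)$ implies $\Delta cg\in\E(\Ga)$ for all $c$ in the commensurator $\Comm(\Delta)$. For arithmetic $\Delta$, the exceptional set is therefore empty or dense. For all other lattices we obtain a bound which is uniform in $\Ga$. Let $\delta(\Ga)$ denote the critical exponent.

\begin{theorem}\label{uniform}
Let $\Delta<G$ be a non-arithmetic lattice.
\begin{enumerate}
\item For any $\delta_0>\max\{d-2,\frac{d-1}2\}$, there exists $N=N(\Delta,\delta_0)$ such that
$$\#\E(\Ga)\le N$$
for every discrete subgroup $\Ga<G$ with $\delta(\Ga)\ge\delta_0$.
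\item There exists $\epsilon=\epsilon(\Delta)>0$ such that for every discrete subgroup $\Ga<G$ with $\delta(\Ga)>d-1-\epsilon$, the set $\E(\Ga)$ is either empty or a single fiber of the finite cover $X\to\Comm(\Delta)\ba G$.
\end{enumerate}
\end{theorem}

For instance, if $\Delta=\Comm(\Delta)$, then a group as in (2) has at most one non-dense orbit, and that orbit is a fixed point. In terms of $\Delta$ alone, (1) says that $\bigcap_{i=0}^Ng_i^{-1}\Delta g_i$ has critical exponent less than $\delta_0$ whenever the cosets $\Delta g_i$ are distinct, and (2) says that $\delta(\Delta\cap g^{-1}\Delta g)\le d-1-\epsilon$ unless $g\in\Comm(\Delta)$.

For $d\ge3$ the threshold in (1) is $d-2$, and it is sharp. Indeed, the non-arithmetic manifolds of \cite{GPS} contain a totally geodesic hypersurface of finite volume, whose fundamental group has exponent $d-2$ and an infinite exceptional set. For $d=2,3$, Zariski density alone gives no uniform bound (Proposition \ref{example}). We do not know whether (1) holds for $d=2$ and $0<\delta_0\le1/2$, and our constants are not effective.

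The second theorem removes all assumptions of size on $\Ga$, including Zariski density. Let $\Ga$ be non-elementary, that is, without finite orbits in $\bH^d\cup\partial\bH^d$. It need not be discrete. Its limit set spans a totally geodesic subspace $\bH^l$ with $2\le l\le d$. Let $S\simeq\SO^\circ(l,1)$ be the corresponding subgroup of $G$, and $Z\simeq\SO(d-l)$ the centralizer of $S$.

\begin{theorem}\label{nonel}
Let $\Delta<G$ be a non-arithmetic lattice and $\Ga<G$ a non-elementary subgroup. Then $\E(\Ga)$ is a closed set of measure zero. More precisely, it is a finite union
$$\E(\Ga)=x_1L_1Z\cup\dots\cup x_nL_nZ,\qquad n\ge0,$$
where each $x_iL_i$ is a closed orbit of a proper connected subgroup $L_i$, which either is trivial or contains $S$.
\end{theorem}

The hypothesis on $\Ga$ is needed: for a cyclic loxodromic group, closed geodesics give a dense set of exceptional points.

Two special cases of Theorem \ref{nonel} are well known. The case $\Ga=\Delta$ is Margulis' commensurator criterion \cite{Ma}. The case $\Ga=S$ is the finiteness of maximal totally geodesic submanifolds, due to Bader, Fisher, Miller and Stover \cite{BFMS}, and for closed $3$-manifolds also to Margulis and Mohammadi \cite{MM}. For general $\Ga$ with semisimple Zariski closure without compact factors, Benoist and Quint showed that orbit closures are homogeneous and described their limits \cite{BQ3}. Eskin and Lindenstrauss classified stationary measures in greater generality \cite{EL}, and B\'enard and He proved effective equidistribution of large finite orbits for arithmetic data \cite{BH}. These last three works apply to arithmetic lattices, and so give no finiteness. Theorem \ref{nonel} relies on \cite{BQ3} and on the superrigidity theorem of \cite{BFMS}; Theorem \ref{uniform} uses neither.

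\medskip

\noindent{\bf On the proofs.}
A non-arithmetic lattice has an unbounded Galois conjugate which does not extend to $G$. This gives a flat projective bundle $\cP$ over $X\times X$, and pairs of points with finite $\Ga$-orbits lift canonically to $\cP$. An argument of Furman \cite{Fu} shows that the Haar measure has no $G$-invariant lift to $\cP$ (Proposition \ref{super}). We construct such a lift from a sequence of groups $\Ga_n$ with more and more fixed points.

The difficulty is that $\Ga_n$ varies and may have no bounded elements other than the identity, so there is no limiting group to which \cite{BQ1} could be applied. Instead we take a limit of the spaces $\Ga_n\ba G$, weighted by the squares of approximate base eigenfunctions. The limit is a $G$-space carrying a Bowen-Margulis-Sullivan measure, whose horospherical conditional measures give no mass to hypersurfaces. This recurrence suffices to show that the fixed point sets equidistribute (Theorem \ref{drift}). The argument uses Ratner's shearing in the form developed by Lindenstrauss \cite{Li} (see also \cite{MO}); it is a measurable counterpart of the unipotent blowup in \cite{LO}.

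To make the limiting lift $G$-invariant, we use a version of Ledrappier's invariance principle \cite{Le}. The same tool gives a Borel density theorem for flat bundles (Theorem \ref{borel}), which allows us to apply \cite{BFMS} to thin subgroups of $S$ and to prove Theorem \ref{nonel}. Taking limits of lifted measures is the strategy of \cite{BFMS} and \cite{EFW}.

\section{Notations and background}
Set $D=d-1$ and $\bS=\partial\bH^d$, and fix $o\in\bH^d$. We view $G$ as the oriented frame bundle of $\bH^d$. Let $A=\{a_t\}$ be the subgroup inducing the frame flow, $MA$ its centralizer with $M$ compact, and $g^\pm=\lim_{t\to\pm\infty}ga_to\in\bS$. We have
$$\fg=\fu^-\oplus(\mathfrak m\oplus\mathfrak a)\oplus\fu^+,\qquad w=w_-+w_0+w_+,$$
where $\Ad(a_{-t})$ acts on the three summands by $e^{-t}$, $1$, $e^t$. Put $U^\pm=\exp\fu^\pm\simeq\br^D$ and $P^\pm=MAU^\pm$. Then $P^\pm$ is the stabilizer of $e^\mp$. The vector field on $\bS$ defined by $w\in\fg$ vanishes at $g^\pm$ if and only if $(\Ad(g^{-1})w)_\pm=0$. For $w\ne0$, its zero set has dimension at most $D-1$.

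We write actions on the right. In particular $G$ acts on $\bS$ and $\bP(\fg)$ by $\xi\mapsto g^{-1}\xi$ and $[w]\mapsto[\Ad(g^{-1})w]$. It acts diagonally on products. Let $m_X$ be the Haar probability measure on $X$. We use two auxiliary $G$-spaces.
\begin{itemize}
\item The compactification $\overline X=X\sqcup\bS$. Here $\Delta g_n\to\xi$ if $\Delta g_n$ leaves every compact set and $g_n^{-1}p_n\to\xi$, where $p_n$ is the center of the cusp horoball containing $g_no$.
\item For $c\in\Comm(\Delta)$, the real blow-up $\widehat X_c$ of $X\times X$ along the closed orbit $(\Delta e,\Delta c)G$. Its exceptional divisor maps equivariantly to $\bP(\fg)$.
\end{itemize}

From now on $\Delta$ is non-arithmetic, except in Proposition \ref{example}. The following is the standard link between arithmeticity and superrigidity.

\begin{lemma}\label{galois}
There exist a group $\Delta<G'<G$, a local field $\bK$ of characteristic zero, an absolutely simple Lie algebra $V$ over $\bK$ and a homomorphism $\rho:G'\to\op{Aut}(V)$ such that:
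\begin{enumerate}
\item $g\in G'$ whenever $\Delta\cap g\Delta g^{-1}$ is Zariski dense;
\item $\rho(\Delta)$ is unbounded and Zariski dense in $\mathbf H:=\op{Aut}(V)^\circ$, and $\rho$ takes unipotent elements to unipotent elements;
\item $\rho|_\Delta$ does not extend to a continuous homomorphism $G\to\op{PGL}(V)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $d=3$, we regard $G=\op{PGL}_2(\mathbb C)$ as a complex group and take traces over $\mathbb C$, so that $\fg$ is always absolutely simple. Let $k$ be the finitely generated field generated by the traces of $\Ad\Delta$. By \cite{Vi}, $\Delta\subset\mathbf G(k)$ for an adjoint $k$-form $\mathbf G$. Put $G'=G\cap\mathbf G(k)$. If $g$ is as in (1) and $\tau\in\op{Aut}(\mathbb C/k)$, then $\tau(g)g^{-1}$ centralizes $\Delta\cap g\Delta g^{-1}$, so $\tau(g)=g$. This proves (1).

There is an embedding of $k$ in a local field $\bK$, other than the inclusion in $\mathbb C$ and its conjugate, which makes $\Delta$ unbounded. Indeed, a transcendental trace can be sent to an element of absolute value greater than $1$ in a $p$-adic field; and if $k$ is a number field, boundedness at all other places would make $\Delta$ arithmetic (\cite[Ch.~IX]{Ma}, \cite[Thm.~8.3.2]{MR}). Let $\rho$ be the adjoint action on $V=\op{Lie}(\mathbf G)\otimes_k\bK$. Then (2) holds by the Borel density theorem.

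If $\rho|_\Delta$ extends, then $\bK$ is archimedean, and the extension has values in $\op{Aut}(V)$ by Borel density. Its differential identifies $V\otimes_\bK\mathbb C$ with a simple factor of $\fg\otimes_\br\mathbb C$. So the embedding either fixes all traces or conjugates all traces, which was excluded.
\end{proof}

\begin{lemma}[Furstenberg]\label{fur}
If $W$ is a rational representation of $\mathbf H$ over $\bK$, then any $\rho(\Delta)$-invariant probability measure on $\bP(W)$ is carried by $\mathbf H$-fixed points.
\end{lemma}
\begin{proof}
Let $W'$ be a component of the smallest finite union of subspaces carrying the measure. It is $\mathbf H$-invariant. The restriction of the measure to $\bP(W')$ is not carried by two proper subspaces, so $\rho(\Delta)$ has bounded image in $\op{PGL}(W')$ by \cite[\S3.2]{Zi}. As $\mathbf H$ is simple and adjoint, it acts trivially on $\bP(W')$.
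\end{proof}

The next two theorems are used only for Theorem \ref{nonel}. Let $S<G$ be a conjugate of $\SO^\circ(l,1)$, $2\le l\le d$, with centralizer $Z$.

\begin{theorem}[{\cite[Thm.~1.6 and \S\S3.2--3.4]{BFMS}}]\label{bfms}
Suppose $l<d$. Let $\ell\subset\br$ be the number field generated by the real traces of $\Ad\Delta$, and $\mathbf G$ the adjoint $\ell$-form with $\Delta\subset\mathbf G(\ell)$. There is a place $v$ of $\ell$ such that, for any faithful irreducible representation $W$ of $\mathbf G$ over $\ell_v$, no $S$-invariant measure on $\Delta\ba(G\times\bP(W))$ projects to $m_X$.
\end{theorem}

Here $v$ is any place, other than the given real one, at which $\Delta$ is unbounded.

Let $\Ga_0$ be a finitely generated discrete Zariski dense subgroup of $S$. Let $\mathcal S$ be the set of closed orbits $Y=xL$, with $L\supset\Ga_0$ a closed subgroup, which carry an $L$-invariant and $\Ga_0$-ergodic probability measure $m_Y$. We give $\mathcal S$ the topology of weak-$*$ convergence of these measures.

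\begin{theorem}[{\cite[Thms.~1.1--1.5]{BQ3}}]\label{bq}
Every $\Ga_0$-orbit closure belongs to $\mathcal S$. The space $\mathcal S$ is compact, and if $Y_n\to Y$ in $\mathcal S$, then $Y_n\subset YZ$ for all large $n$.
\end{theorem}

In \cite{BQ3}, compactness is stated for the sets $Y$ meeting a given compact set. In our case every $\Ga_0$-orbit meets one fixed compact set. Indeed, choose the cusp horoballs so far apart that no generator of $\Ga_0$ can jump between two of them. An orbit contained in the cusps would then give a set $g\Ga_0o$ inside a single horoball, which is impossible.

\section{Invariant lifts to flat projective bundles}
Let $r\in\{1,2\}$ and $B=X^r$, with Haar measure $m_B$. Let $\pi$ be a representation of $\Delta^r$ on a finite dimensional space $W$ over a local field $\bK$, taking unipotent elements to unipotent elements. The group $G$ acts on
$$\cP(W):=\Delta^r\ba(G^r\times\bP(W))$$
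through the first coordinate. A \emph{lift} is a probability measure on $\cP(W)$ which projects to $m_B$. Equivalently, it is a $\Delta^r$-equivariant measurable family $(\nu_x)_{x\in G^r}$ of probability measures on $\bP(W)$.

We have $\|\pi(\alpha)\|\le Ce^{C\dist(o,\alpha o)}$ for $\alpha\in\Delta^r$, where $o$ also denotes the base point of $(\bH^d)^r$. To see this, we may take $r=1$. Cutting $[o,\alpha o]$ into cusp excursions and bounded segments reduces the claim to $\alpha$ in one of finitely many cusp subgroups. These are virtually abelian and unipotent, so $\|\pi(\alpha)\|$ is polynomial in the word length, which is at most exponential in $\dist(o,\alpha o)$.

Thus $\sup_\alpha e^{-C\dist(xo,\alpha o)}\|\pi(\alpha)^{-1}v\|$ is an equivariant family of norms on $W$. Changing it by a bounded factor, we get a Borel equivariant family $\|\cdot\|_x$ of Euclidean or Hermitian norms (sup-norms in some basis, if $\bK$ is non-archimedean) such that
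\begin{equation}\label{bdd}
\|\cdot\|_{xg}\asymp\|\cdot\|_x\quad\text{uniformly for $x\in G^r$ and $g$ in compact subsets of $G$}.
\end{equation}

Fix $a\in Ma_t$ with $t>0$. It acts ergodically on $B$. Let $W=\bigoplus_jW_j(x)$ be its Oseledets decomposition, with exponents increasing in $j$ \cite[\S V.2]{Ma}. The sum $W_{\le j}(x)$ is defined by the growth of $\|v\|_{xa^n}$ as $n\to+\infty$, so by \eqref{bdd} it depends only on $xP^-$. Similarly $W_{\ge j}(x)$ depends only on $xP^+$. Let $j_{\max}(x,v)$ and $j_{\min}(x,v)$ be the largest and smallest indices of the non-zero components of $v$. These functions are invariant under $P^-$ and $P^+$ respectively. We say that a lift is \emph{split} if $j_{\max}=j_{\min}$ almost everywhere.

The following is a form of Ledrappier's invariance principle. We give a proof since $\bK$ may be non-archimedean.

\begin{lemma}\label{ip}
Let $T$ be an invertible measure preserving transformation of a probability space $(\Om,\la)$, and $\nu_\om$ a measurable family of lifts with $\nu_{T\om}=\nu_\om a$. Then for almost every $\om$:
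\begin{enumerate}
\item $\nu_\om$ is split;
\item if $u\in U^+\cup U^-$ and $\nu_\om u$ is split, then $\nu_\om u=\nu_\om$.
\end{enumerate}
\end{lemma}
\begin{proof}
The forward and backward Birkhoff averages of $\log(\|v\|_{xa}/\|v\|_x)$ are the exponents of index $j_{\max}$ and $j_{\min}$. They agree almost everywhere for the invariant measure $d\nu_\om\,d\la(\om)$. This proves (1).

By symmetry we prove (2) only for $U^-$. Consider the map
$$\gr(x,[v])=(x,W_{<j}(x)+\bK v),\qquad j=j_{\max}(x,v),$$
to the associated bundle of Grassmannians. It is $P^-$-equivariant, and injective on $\{j_{\max}=j_{\min}\}$. So it suffices to show that $\bar\nu_\om:=\gr_*\nu_\om$ is $U^-$-invariant. Its fiber measure $\bar\nu_{\om,x}$ lives on
$$Q(x):=\bigsqcup_j\bP(W_{\le j}(x)/W_{<j}(x)),$$
a space which depends only on $xP^-$. Let $d_x$ be the metric on $Q(x)$ given on each piece by $\|v\wedge v'\|_x/\|v\|_x\|v'\|_x$ for the quotient norm, with distinct pieces at distance $1$.

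Fix $u\in U^-$. Let $\epsilon_0,\epsilon_1,\dots$ be independent and uniform in $\{0,1\}$, and set
$$w=\prod_{k\ge0}a^{-k}u^{\epsilon_k}a^k\in U^-,\qquad\theta_{\om,x}=\mathbb E\,\bar\nu_{\om,xw}.$$
For $z=(\om,x)$ and $i\in\{0,1\}$, put $zs_i=(T^{-1}\om,xu^ia^{-1})$. Since $\bar\nu_{T\om,xa}=\bar\nu_{\om,x}$, we have
$$\theta_z=\tfrac12(\theta_{zs_0}+\theta_{zs_1}).$$
The chain $z_k=zs_{\epsilon_0}\cdots s_{\epsilon_{k-1}}=(\om_k,x_k)$ preserves $\la\otimes m_B$. We have $x_k=xw_ka^{-k}$ with $w_k\in U^-$ bounded, and each quotient $W_{\le j}/W_{<j}$ has a single exponent. Hence $d_{x_k}\le C_kd_x$, where $\frac1k\log C_k$ is bounded and tends to $0$ in probability.

Let $\Phi(z)\le1$ be the Wasserstein distance between $\theta_{zs_0}$ and $\theta_{zs_1}$ for $d_x$. Given $z$, $\eta>0$ and $n$, partition $Q(x)$ into $e^{O(\eta n+1)}$ cells of $d_x$-diameter at most $e^{-\eta n}$. Let $e_k$ be the $\ell^1$-distance between the distributions of $\theta_{z_ks_0}$ and $\theta_{z_ks_1}$ on these cells. By Pinsker's inequality, the expected entropy of the partition for $\theta_{z_k}$ drops by at least $\frac18\mathbb E\,e_k^2$ from step $k$ to step $k+1$. So $\sum_{k<n}\mathbb E\,e_k^2=O(\eta n+1)$. On the other hand,
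$$\Phi(z_k)\le e_k+\min(1,C_ke^{-\eta n}).$$
Square, average over $k<n$ and over $z$, and let $n\to\infty$. This gives $\int\Phi^2=O(\eta)$, and therefore $\Phi=0$.

Thus $\theta_{zs_0}=\theta_{zs_1}=\theta_z$. This means that the measure $\theta_\om=\mathbb E\,\bar\nu_\om w^{-1}$ is $u$-invariant and that $\theta_{T\om}=\theta_\om a$. Consequently
$$\theta_\om=\theta_{T^{-n}\om}a^n=\mathbb E\,\bar\nu_\om(a^{-n}w^{-1}a^n)\longrightarrow\bar\nu_\om .$$
So $\bar\nu_\om$ is $u$-invariant for almost every $\om$. Let $u$ run over a countable dense subset of $U^-$.
\end{proof}

\begin{theorem}\label{borel}
If $\Ga$ is a Zariski dense subgroup of $S$, then every $\Ga$-invariant lift is $S$-invariant.
\end{theorem}
\begin{proof}
Let $\nu$ be such a lift. After a conjugation, $\Ga$ contains an element $a$ as above, and $\nu$ is split by Lemma \ref{ip}. Choose $\gamma\in\Ga$ with $\gamma e^-\notin\{e^+,e^-\}$. Then $\gamma=up$ with $e\ne u\in U^-\cap S$ and $p\in P^+$. So $\nu u=\nu p^{-1}$, and
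$$\int j_{\max}\,d(\nu u)=\int j_{\max}\,d\nu=\int j_{\min}\,d\nu=\int j_{\min}\,d(\nu u).$$
Hence $\nu u$ is split, and $\nu u=\nu$ by Lemma \ref{ip}. The stabilizer of $\nu$ in $S$ is closed, and contains $\Ga$ as well as the sequence $a^{-n}ua^n\to e$. Its Lie algebra is therefore a non-zero ideal, so it equals $S$.
\end{proof}

\section{Superrigidity on the product space}
With $\rho$ as in Lemma \ref{galois}, let $\Delta\times\Delta$ act on $\op{End}V$ by $T\mapsto\rho(\alpha_1)T\rho(\alpha_2)^{-1}$. Let $\cP:=\cP(\op{End}V)$ be the resulting bundle over $X\times X$.

Suppose that $\Delta g_1$ and $\Delta g_2$ have finite orbits under the same Zariski dense subgroup. Then $g_1g_2^{-1}\in G'$ by Lemma \ref{galois}(1), and
\begin{equation}\label{section}
s(\Delta g_1,\Delta g_2):=[g_1,g_2,\rho(g_1g_2^{-1})]\in\cP
\end{equation}
is well defined. It satisfies $s(x_1h,x_2h)=s(x_1,x_2)h$ for all $h\in G$.

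\begin{proposition}\label{super}
There is no $G$-invariant lift on $\cP$.
\end{proposition}
\begin{proof}
The fiber measure of such a lift at $(g_1,g_2)$ depends only on $g=g_1g_2^{-1}$. So we get probability measures $\theta_g$ on $\bP(\op{End}V)$ with
$$\theta_{\alpha_1g\alpha_2}=\rho(\alpha_1)\theta_g\rho(\alpha_2)\qquad(\alpha_1,\alpha_2\in\Delta).$$
The law of $\ker T$ under $\theta_g$ depends only on $\Delta g$, and its average over $X$ is $\rho(\Delta)$-invariant. Since $V$ is irreducible, Lemma \ref{fur} and the Pl\"ucker embedding show that $\ker T=0$ almost surely. So $\theta_g$ lives on $\op{PGL}(V)$.

Following \cite{Fu}, consider the law of $T_1T_2T_3^{-1}$, where $T_1,T_2,T_3$ are independent with laws $\theta_g$, $\theta_{g^{-1}h}$, $\theta_h$. It depends only on $(g\Delta,h\Delta)$. It is conjugated by $\rho(\alpha)$ when $(g,h)$ is replaced by $(\alpha g,\alpha h)$. Its average over $(G/\Delta)^2$ is thus invariant under conjugation by $\rho(\Delta)$. By Lemma \ref{fur} and Schur's lemma, $T_1T_2=T_3$ almost surely.

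Hence $\theta_g$ is a point mass at some $\varphi(g)$, and $\varphi(g)\varphi(g^{-1}h)=\varphi(h)$ almost everywhere. So $\varphi$ agrees almost everywhere with a continuous homomorphism \cite[App.~B]{Zi}. Since $\varphi(\alpha g)=\rho(\alpha)\varphi(g)$, this homomorphism extends $\rho|_\Delta$, contrary to Lemma \ref{galois}(3).
\end{proof}

\section{Limits of subgroups with large critical exponent}
In this section and the next, $\Ga_n<G$ are torsion-free discrete subgroups with
$$\delta(\Ga_n)\to\delta>\max\{D-1,D/2\}.$$
We are also given a compact metrizable $G$-space $\mathcal Y$ and points $y_n\in\mathcal Y$ fixed by $\Ga_n$. Put $\mathcal Y_\infty=\bigcap_n\overline{\bigcup_{k\ge n}y_kG}$.

We use two facts from \cite[\S2]{Su}. First, if $\delta(\Ga)\ge D/2$, the bottom of the $L^2$-spectrum of $\Ga\ba\bH^d$ is $\delta(\Ga)(D-\delta(\Ga))$. Second, any positive eigenfunction $\phi$ on $\bH^d$ with eigenvalue $\kappa:=\delta(D-\delta)$ and $\phi(o)=1$ has the form
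$$\phi(z)=\int_\bS e^{\delta\beta_\xi(o,z)}\,d\mu(\xi)$$
for a unique probability measure $\mu$. Here $\beta_\xi(o,z)=\lim_{z'\to\xi}\dist(o,z')-\dist(z,z')$. These functions form a compact space $\mathcal F_\delta$, on which $G$ acts by $(\phi\cdot g)(z)=\phi(gz)/\phi(go)$. Set
$$\Om:=\mathcal F_\delta\times\mathcal Y_\infty,$$
and write $\phi_\om$, $\mu_\om$ for the function and the measure attached to $\om\in\Om$.

\begin{lemma}\label{limit}
There is a probability measure $\sm$ on $\Om$ such that
\begin{equation}\label{qi}
\int F(\om g)\,\phi_\om(go)^2\,d\sm(\om)=\int F\,d\sm\qquad(g\in G,\ F\in C(\Om)).
\end{equation}
\end{lemma}
\begin{proof}
Choose unit vectors $f_n\ge0$ in $L^2(\Ga_n\ba\bH^d)$ whose Rayleigh quotients are within $1/n$ of the bottom of the spectrum. Their spectral measures converge to the point mass at $\kappa$. An integrable radial kernel $q$ acts as a bounded continuous function $\hat q$ of the Laplacian, so $\|q*f_n-\hat q(\kappa)f_n\|_2\to0$.

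Take $p(z,z')=e^{-(D+1)\dist(z,z')}$ and $\psi_n=p*f_n/\|p*f_n\|_2$. As $\hat p(\kappa)>0$, we have $\|\psi_n-f_n\|_2\to0$. Moreover $\log\psi_n$ is $(D+1)$-Lipschitz. Let $\mathcal F\supset\mathcal F_\delta$ be the compact $G$-space of positive functions with this Lipschitz property and value $1$ at $o$. Let $\sm_n$ be the image of the probability measure $\psi_n(ho)^2dh$ on $\Ga_n\ba G$ under
$$h\mapsto(\psi_n(h\,\cdot)/\psi_n(ho),\,y_nh)\in\mathcal F\times\mathcal Y.$$
It satisfies \eqref{qi}. So does any weak-$*$ limit $\sm$, which is supported on $\mathcal F\times\mathcal Y_\infty$. For any continuous radial $q$ of compact support,
$$\int|q*\phi_\om(o)-\hat q(\kappa)|^2\,d\sm_n(\om)=\|q*\psi_n-\hat q(\kappa)\psi_n\|_2^2\to0.$$
As $\sm$ is quasi-invariant, almost every $\phi_\om$ satisfies $q*\phi_\om=\hat q(\kappa)\phi_\om$ on all of $\bH^d$, for all such $q$. Hence $\phi_\om\in\mathcal F_\delta$.
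\end{proof}

For $\om\in\Om$, define the Bowen-Margulis-Sullivan measure on $G$ in Hopf coordinates by
$$d\sfb_\om(g)=e^{\delta\beta_{g^+}(o,go)+\delta\beta_{g^-}(o,go)}\,d\mu_\om(g^+)\,d\mu_\om(g^-)\,dt\,dm,$$
where $dt\,dm$ is the Haar measure of $AM$. It is right $A$-invariant, and $\sfb_{\om h}=\phi_\om(ho)^{-2}(h^{-1})_*\sfb_\om$. Its conditional measure on $gU^\pm$ is proportional to $\sigma^\pm_{\om g}$, where
$$d\sigma_\om^\pm(u)=e^{\delta\beta_{u^\pm}(o,uo)}\,d\mu_\om(u^\pm)\qquad(u\in U^\pm).$$
The measure $\sigma^+_{\om a_t}$ is proportional to the dilation of $\sigma^+_\om$ by $e^t$.

By \eqref{qi}, the image of $d\sfb_\om(g)\,d\sm(\om)$ under $(\om,g)\mapsto(\om g,g)$ is invariant under left translations of the second variable. The $\sfb_\om$-measure of a compact set is bounded uniformly in $\om$. So there is a finite measure $\la$ on $\Om$ such that
\begin{equation}\label{palm}
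\iint F(\om g,g)\,d\sfb_\om(g)\,d\sm(\om)=\iint F(\om,g)\,dg\,d\la(\om).
\end{equation}
It is $A$-invariant. A subset of $\Om$ is $\la$-conull if and only if it contains $\om g$ for $\sm$-almost all $\om$ and $\sfb_\om$-almost all $g$. Such a set therefore contains $\om u$ for $\la$-almost all $\om$ and $\sigma^\pm_\om$-almost all $u$.

\begin{lemma}\label{dim}
For $\sm$-almost every $\om$, the measure $\mu_\om$ vanishes on all sets of Hausdorff dimension at most $D-1$.
\end{lemma}
\begin{proof}
Let $\Om'$ be the $G$-invariant set where $\mu_\om$ is a point mass. By \eqref{qi}, $\sm(\Om')=\int_{\Om'}\phi_\om(z)^2d\sm$ for all $z\in\bH^d$. The average of $e^{2\delta\beta_\xi(o,z)}$ over the sphere of radius $t$ about $o$ tends to infinity with $t$, because $2\delta>D$. So $\sm(\Om')=0$.

Let $\xi_t$ be the ray from $o$ to $\xi$, and put $r_\om(\xi)=\lim_{t\to\infty}\frac1t\log\phi_\om(\xi_t)$. Apply Birkhoff's theorem for $\la$, in both time directions, to the additive cocycle $\log\phi_\om(a_to)$. By \eqref{palm}, for $\sm$-almost every $\om$ the limit exists $\mu_\om$-almost everywhere, and
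$$r_\om(\xi)=-r_\om(\xi')\quad\text{for $\mu_\om\otimes\mu_\om$-almost all pairs $\xi\ne\xi'$}.$$
So each of the sets $\{r_\om>0\}$ and $\{r_\om<0\}$ is null or carried by one atom. But $r_\om>0$ at an atom, so the second set is null. As $\mu_\om$ is not a point mass, the first is null too.

Finally $\phi_\om(\xi_t)\gg e^{\delta t}\mu_\om(B(\xi,e^{-t}))$. So $\mu_\om$ has lower local dimension at least $\delta>D-1$ almost everywhere.
\end{proof}

In particular $\sfb_\om\ne0$ almost surely, so $\la$ and $\sm$ have the same $G$-invariant null sets. We rescale $dg$ so that $\la$ is a probability measure. Almost surely, $\sigma^\pm_\om$ vanishes on proper algebraic subsets of $U^\pm$.

\begin{lemma}\label{noeq}
If $\eta_\om$ is a $G$-equivariant Borel family of measures of mass at most $1$ on $\bP(\fg)$ or on $\bS$, then $\eta_\om=0$ almost surely.
\end{lemma}
\begin{proof}
By Poincar\'e recurrence for $d\eta_\om\,d\la(\om)$, the measure $\eta_\om$ is carried by $A$-fixed points for $\la$-almost every $\om$. In $\bP(\fg)$, these satisfy $w_+=0$ or $w_-=0$. By \eqref{palm}, for $\sm$-almost every $\om$ and $\eta_\om\otimes\sfb_\om$-almost every $([w],g)$, the vector field $w$ vanishes at $g^+$ or at $g^-$. For fixed $w\neq0$, this happens only for a null set of $g$, by Lemma \ref{dim}. So $\eta_\om=0$. The proof for $\bS$ is the same, the condition being $\xi\in\{g^+,g^-\}$.
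\end{proof}

\begin{lemma}\label{liftinv}
Let $\tilde\nu_\om$ be a $G$-equivariant Borel family of measures on $\cP$, almost all of which are lifts. Then almost all of them are $G$-invariant.
\end{lemma}
\begin{proof}
Apply Lemma \ref{ip} with $a=a_1$ and $T\om=\om a_1$. For $\la$-almost all $\om$ and $\sigma_\om^\pm$-almost all $u$, the lift $\tilde\nu_\om u=\tilde\nu_{\om u}$ is split, and so equals $\tilde\nu_\om$. A proper closed subgroup of $U^\pm$ lies in a countable union of hyperplanes, and is therefore $\sigma^\pm_\om$-null. Hence $\tilde\nu_\om$ is invariant under $U^+$ and $U^-$, which generate $G$.
\end{proof}

\section{Unipotent drift in the fibers}
\begin{theorem}\label{drift}
Let $\nu_\om$, $\om\in\Om$, be a $G$-equivariant Borel family of measures on $X$, almost all of which are probability measures without atoms. Then $\nu_\om=m_X$ almost surely.
\end{theorem}

Let $\tilde\la$ be the $A$-invariant probability measure $d\nu_\om(x)\,d\la(\om)$ on $\Om\times X$. If $x$ is fixed by a non-trivial element of $U^+$, then $xa_{-t}$ diverges as $t\to+\infty$. By recurrence, such points form a $\tilde\la$-null set. We use leafwise measures as in \cite[\S\S3--4]{Li}, for two actions of $U^+$.

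The first is the diagonal action. By \eqref{palm}, the map $(\om,x,g)\mapsto(\om g,xg,g)$ sends $d\sfb_\om(g)\,d\nu_\om(x)\,d\sm(\om)$ to $\tilde\la\otimes dg$. It conjugates right translation of $g$ to the diagonal action. Since $dg$ is invariant, it follows that the leafwise measure of $\tilde\la$ at $(\om,x)$ is proportional to $\sigma_\om^+$. Let $B_R$ be the ball of radius $R$ about the origin of $U^+$. The maximal inequality of Lindenstrauss and Rudolph \cite[Thm.~A.1]{Li} now says that for any Borel set $\Sigma$, the points $y=(\om,x)$ such that
\begin{equation}\label{max}
\sigma_\om^+\{u\in B_R:yu\in\Sigma\}\ge\tfrac9{10}\sigma^+_\om(B_R)\quad\text{for all }R>0
\end{equation}
form a set of measure $1-O(1-\tilde\la(\Sigma))$.

The second action is $(\om,x)\mapsto(\om,xv)$. Let $f(y)$ be its leafwise measure, normalized to give mass $1$ to $B_1$. For almost every $\om$, $f(\om,\cdot)$ is the system of leafwise measures of $\nu_\om$. We have:
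\begin{itemize}
\item[(a)] there is a conull set $\Sigma_0$ such that if $(\om,x)$ and $(\om,xv)$ lie in $\Sigma_0$, with $v\in U^+$, then $f(\om,x)$ is proportional to the translate of $f(\om,xv)$ by $v$;
\item[(b)] for each $t$, $f(ya_t)$ is almost surely proportional to the dilation of $f(y)$ by $e^t$;
\item[(c)] $f(yu)=f(y)$ for almost all $y=(\om,x)$ and $\sigma^+_\om$-almost all $u$.
\end{itemize}
The first two are general properties. The third follows from $\nu_{\om u}=\nu_\om u$, the commutativity of $U^+$ and Fubini's theorem.

Let $I(y)<U^+$ be the closed group of translations preserving $f(y)$ up to a scalar. The dilation in (b) rescales the discrete part of $I(y)$, and also the logarithm of the scalar. So by Poincar\'e recurrence, $I(y)$ is almost surely a linear subspace which preserves $f(y)$ exactly, and $I(ya_t)=I(y)$.

\begin{lemma}\label{pairs}
If $\tilde\la(\Sigma)>0$, there exist $c>0$ and points $(\om_k,x_k)$, $(\om_k,x_k\exp w_k)$ of $\Sigma$ with $0\ne w_k\to0$ and $|(w_k)_-|\ge c|w_k|$.
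\end{lemma}
\begin{proof}
By \eqref{palm}, there are a typical $\om$, a compact set $C\subset G$ and $\eta>0$ such that
$$C_x:=\{g\in C:(\om g,xg)\in\Sigma\}$$
satisfies $\sfb_\om(C_x)\ge3\eta$ for a set of $x$ of positive $\nu_\om$-measure. By Lusin's theorem, $x\mapsto1_{C_x}\in L^1(\sfb_\om)$ is continuous on a compact subset of positive measure of that set. This subset is infinite, as $\nu_\om$ has no atoms. So we find $x$ and $0\ne w_k'\to0$ with $\sfb_\om(C_x\cap C_{x\exp w_k'})\ge2\eta$. We may assume that $w_k'/|w_k'|\to w$.

By Lemma \ref{dim}, $|(\Ad(g^{-1})w)_-|$ is bounded away from $0$ outside a subset of $C$ of measure at most $\eta$. Choose $g_k\in C_x\cap C_{x\exp w_k'}$ outside that subset. For large $k$, take $\om_k=\om g_k$, $x_k=xg_k$ and $w_k=\Ad(g_k^{-1})w'_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{drift}]
It suffices to show that $I(y)=U^+$ almost surely. Indeed, $\nu_\om$ is then $U^+$-invariant and gives no mass to the compact $U^+$-orbits, so it equals $m_X$ by \cite{Da}. Suppose that $I(y)\ne U^+$ on a set of positive measure. We choose four sets, each of measure close to $1$.
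\begin{itemize}
\item $\Sigma_1\subset\Sigma_0$ is a compact set on which $f$ and $I$ are continuous.
\item $\Sigma_2$ is the set of $y\in\Sigma_1$ satisfying (c), and \eqref{max} for $\Sigma=\Sigma_1$.
\item $\Sigma_3$ is the set of $(\om,x)$ such that
$$\sigma_\om^+\{u\in B_1:|q(u)|<c_1\|q\|\}\le\tfrac1{10}\sigma^+_\om(B_1)$$
for all quadratic forms $q$ on $U^+$. For small $c_1>0$ it has measure close to $1$, by Lemma \ref{dim} and compactness of $\{\|q\|=1\}$.
\item $\Sigma_4$ is the set of $y$ such that $I(ya_t)=I(y)$ for almost all $t$, and for all $T>0$ both $\{t\in[0,T]:ya_t\notin\Sigma_2\}$ and $\{t\in[0,T]:ya_{-t}\notin\Sigma_3\}$ have length at most $T/10$. Here we use the maximal ergodic theorem.
\end{itemize}
We can thus arrange that $\Sigma_4\cap\{I\ne U^+\}$ has positive measure. Lemma \ref{pairs} gives a sequence of pairs $y=(\om,x)$, $y'=(\om,x\exp w)$ in this set; we omit the index $k$. Put $\tau=-\log|w_-|$, so that $\tau\to\infty$ and $|w|=O(e^{-\tau})$.

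By the definition of $\Sigma_4$, at least $6/10$ of the times $t\in[0,\tau/2]$ satisfy
$$ya_t\in\Sigma_2,\quad y'a_t\in\Sigma_2,\quad ya_{(t-\tau)/2}\in\Sigma_3,\quad I(ya_t)=I(y).$$
Fix such a $t$, and put $R=e^{(\tau+t)/2}$ and $\bar w=\Ad(a_{-t})w$. Then
$$|\bar w|=O(e^{-\tau/2}),\qquad|\bar w_-|=R^{-2},\qquad R|\bar w_0|=O(e^{-\tau/4}).$$
So uniformly for $u=\exp\bt\in B_R$,
\begin{equation}\label{shear}
\Ad(u^{-1})\bar w=\bar w-[\bt,\bar w]+\tfrac12[\bt,[\bt,\bar w]]=Q(\bt/R)+o(1),
\end{equation}
where $Q(\bt)=\frac12[\bt,[\bt,\hat w]]\in\fu^+$ and $\hat w=w_-/|w_-|$. In Euclidean coordinates, $Q(\bt)$ is a fixed non-zero multiple of $|\bt|^2\hat w-2\langle\bt,\hat w\rangle\bt$, so its values span $\fu^+$. Let $\theta$ be a unit linear form on $\fu^+$ vanishing on $I(y)$. By compactness, $\|\theta\circ Q\|$ is bounded below independently of $k$.

The measure $\sigma^+_{\om a_t}$ is proportional to the dilation of $\sigma^+_{\om a_{(t-\tau)/2}}$ by $R$. Hence the definitions of $\Sigma_2$ and $\Sigma_3$ provide $u=\exp\bt\in B_R$ such that $z=ya_tu$ and $z'=y'a_tu$ lie in $\Sigma_1$, and
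$$f(z)=f(ya_t),\qquad f(z')=f(y'a_t),\qquad|\theta(Q(\bt/R))|\ge c_2,$$
with $c_2>0$ independent of $k$. In particular $I(z)=I(y)$.

Now pass to a subsequence along which $z$, $z'$, $\theta$ and $Q(\bt/R)$ converge. By \eqref{shear}, the limits of $z$ and $z'$ are points $z_\infty=(\om_\infty,x_\infty)$ and $(\om_\infty,x_\infty v)$ of $\Sigma_1$, where $v\in U^+$ and $|\theta_\infty(\log v)|\ge c_2$. The points $ya_t$ and $y'a_t$ lie in $\Sigma_1$ and their distance tends to $0$, so $f$ takes the same value at the two limit points. By (a), $v\in I(z_\infty)$. But $\theta_\infty$ vanishes on $I(z_\infty)$, by continuity of $I$ on $\Sigma_1$. This is a contradiction.
\end{proof}

\section{Non-elementary subgroups}
Let $S$, $Z$, $\Ga_0$ and $\mathcal S$ be as in Theorem \ref{bq}. If $Y=xL\in\mathcal S$, then $Y$ is a finite union of closed $L^\circ$-orbits, which $\Ga_0$ permutes transitively. So we may assume $L=L^\circ\Ga_0$. The Lie algebra $\mathfrak l$ of $L$ is normalized by $S$. We claim that
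\begin{equation}\label{alt}
L^\circ\subset Z\quad\text{or}\quad L^\circ\supset S.
\end{equation}
Indeed, $\fg=\mathfrak s\oplus\mathfrak z\oplus(\br^{l,1}\otimes\br^{d-l})$ as an $S$-module. If $l\ge3$, a non-trivial irreducible submodule is $\mathfrak s$, or is some $\br^{l,1}\otimes v$, whose brackets span $\mathfrak s$. If $l=2$, it has the form $\zeta\mathfrak s$, $\zeta\in\mathbb C^*$, in a copy of $\mathfrak s\otimes\mathbb C$, and $\zeta\mathfrak s+\zeta^2\mathfrak s\supset\mathfrak s$.

\begin{proposition}\label{isolated}
$X$ is an isolated point of $\mathcal S$.
\end{proposition}
\begin{proof}
Suppose that $Y_n\to X$ with $Y_n\ne X$. If $S=G$, the sets $Y_n$ are finite by \eqref{alt}. The measures $s_*(m_{Y_n}\otimes m_{Y_n})$ given by \eqref{section} then accumulate on a $\Ga_0$-invariant lift on $\cP$. By Theorem \ref{borel} this lift is $G$-invariant, contrary to Proposition \ref{super}.

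Suppose that $S\ne G$, and use the notation of Theorem \ref{bfms}. Write $Y_n=\Delta g_nL_n$. The group $L_n$ lies in a proper real algebraic subgroup: in $S$ if $\mathfrak l_n=0$, and in the normalizer of $\mathfrak l_n$ otherwise. The group $\Delta_n=\Delta\cap g_nL_ng_n^{-1}$ is infinite, being a lattice in a non-compact group. So the Lie algebra $\mathfrak j_n$ of its Zariski closure is defined over $\ell$, is $\Delta_n$-invariant, and is not an ideal.

Passing to a subsequence, we may assume that $i=\dim\mathfrak j_n$ is constant, and that the line $\wedge^i\mathfrak j_n$ has a non-zero projection $p_n\in\bP(W)$ to a fixed non-trivial irreducible summand $W$ of $\wedge^i(\op{Lie}(\mathbf G)\otimes\ell_v)$. The representation $W$ is faithful. For $d\ne3$ this is because $\mathbf G$ is absolutely simple and adjoint. For $d=3$ we have $L_n\subset S$ and $i=3$, and the non-trivial constituents of $\wedge^3(\mathfrak{sl}_2\oplus\mathfrak{sl}_2)$ are copies of $\mathfrak{sl}_2\otimes\mathfrak{sl}_2$.

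The map $\Delta g_nh\mapsto[g_nh,p_n]$, $h\in L_n$, is a well defined $L_n$-equivariant section of $\cP(W)$ over $Y_n$. The images of $m_{Y_n}$ accumulate on a $\Ga_0$-invariant lift. By Theorem \ref{borel} it is $S$-invariant, contrary to Theorem \ref{bfms}.
\end{proof}

The next lemma disposes of compact factors in the Zariski closure. Let $\Ga$, $S$, $Z$ be as in Theorem \ref{nonel}. The subgroup $\Ga'=\Ga\cap SZ$ has index at most $2$ in $\Ga$, and its projection $\Ga_1$ to $S$ is Zariski dense in $S$.

\begin{lemma}\label{compact}
We have $\E(\Ga)=\E(\Ga_1)$.
\end{lemma}
\begin{proof}
As $\Ga'Z=\Ga_1Z$, it suffices to show that $x\Ga$ is dense if and only if $x\Ga'Z$ is dense, and to apply this to $\Ga_1$ as well. Put $F=\overline{x\Ga'}$. If $x\Ga$ is dense, then the closed $\Ga'$-invariant set $FZ$ has positive measure, and so equals $X$ by ergodicity.

Conversely, suppose that $FZ=X$. Choose a loxodromic element $hz_0\in\Ga'$ with $h\in S$ and $z_0\in Z$. Since $h$ is mixing on $X$, there is $y\in X$ such that the points $(yh^n,z_0^n)$ are dense in $X\times\overline{\langle z_0\rangle}$. The set $F$ contains $yz$ for some $z\in Z$, and hence all the points $yh^nzz_0^n$. These are dense in $X$.
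\end{proof}

\noindent{\bf Proof of Theorem \ref{nonel}.}
The group $\Ga_1$ contains a Schottky subgroup $\Ga_0$ which is Zariski dense in $S$. (See \cite[Lem.~7.3]{LO} if $\Ga_1$ is discrete. Otherwise $\Ga_1$ is dense in $S$, and we perturb a Schottky generating set.) By Theorem \ref{bq}, any compact subset of $\mathcal S$ has finitely many members $Y_i$ such that all its members lie in $\bigcup_iY_iZ$.

By Proposition \ref{isolated}, this applies to $\mathcal S-\{X\}$. Since $\E(\Ga_0)$ is the union of the members of $\mathcal S-\{X\}$ and is $Z$-invariant, it is closed. It is null by ergodicity. It follows that
$$\E(\Ga_1)=\{x\in X:x\Ga_1\subset\E(\Ga_0)\}$$
is also closed and null, and it is invariant under $\Ga_0Z$. The set $\{Y\in\mathcal S:Y\subset\E(\Ga_1)\}$ is compact, so $\E(\Ga_1)$ is a finite union of sets $YZ$ with $Y\ne X$. Now \eqref{alt} and Lemma \ref{compact} finish the proof. \qed

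\section{Uniform bounds and conclusion}
We first show that some lower bound on the size of $\Ga$ is needed in Theorem \ref{uniform}. The construction uses the classical involution of a two-generator Kleinian group, in the spirit of the trace identities of \cite{Ho}.

\begin{proposition}\label{example}
Let $d\in\{2,3\}$ and let $\Delta<G$ be any lattice. For each $n$, some Zariski dense subgroup of $\Delta$ has $n$ fixed points in $X$.
\end{proposition}
\begin{proof}
Suppose that a Zariski dense $\Ga<\Delta$ fixes $\Delta g_1,\dots,\Delta g_n$. Consider quadruples $(\xi_1,\dots,\xi_4)$ of distinct limit points of $\Ga$. We require that $\{\xi_1,\xi_2\}$ and $\{\xi_3,\xi_4\}$ be linked if $d=2$, and that the four points lie on no circle if $d=3$. There is a unique involution $\iota\in G$ exchanging $\xi_1$ with $\xi_2$ and $\xi_3$ with $\xi_4$. It depends continuously on the quadruple and takes uncountably many values. So it avoids the closed countable set $\bigcup_i\Delta g_i$ on a non-empty open set of quadruples.

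We may therefore take $\{\xi_1,\xi_2\}$ and $\{\xi_3,\xi_4\}$ to be the fixed points of loxodromic elements $\gamma,\gamma'\in\Ga$, with $\iota\notin\bigcup_i\Delta g_i$. As $\iota$ conjugates both $\gamma$ and $\gamma'$ to their inverses, the Zariski dense group $\langle\gamma,\gamma'\rangle$ also fixes the new point $\Delta\iota$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{uniform}.}
A discrete group $\Ga$ with $\delta(\Ga)>\max\{D-1,D/2\}$ is non-elementary and preserves no proper totally geodesic subspace, so it is Zariski dense. By \cite{BQ1}, any finite subset of $\E(\Ga)$ is then fixed pointwise by a subgroup of finite index. This subgroup has the same critical exponent, and by Selberg's lemma for $\Delta$ we may take it torsion-free.

\medskip

\noindent{\bf Part (1).} If the claim fails, there are torsion-free discrete groups $\Ga_n$ with $\delta(\Ga_n)\to\delta\ge\delta_0$, fixing pointwise sets $F_n\subset X$ with $\#F_n\to\infty$. Define:
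\begin{itemize}
\item $\nu_n$, the uniform probability measure on $F_n$, viewed on $\overline X$;
\item $\hat\nu_n$, the uniform probability measure on pairs of distinct points of $F_n$, viewed on $\widehat X_e$;
\item $\tilde\nu_n=s_*(\nu_n\otimes\nu_n)$, a measure on $\cP$.
\end{itemize}
Let $\mathcal Y$ be the space of triples of measures of mass at most $1$ on $\overline X$, $\widehat X_e$ and $\cP$, with the weak-$*$ topology. The point $y_n=(\nu_n,\hat\nu_n,\tilde\nu_n)$ is fixed by $\Ga_n$. The construction of Section 5 gives a space $\Om$ and equivariant families $\nu_\om$, $\hat\nu_\om$, $\tilde\nu_\om$. The projections of $\widehat X_e$ and $\cP$ to $X\times X$ are proper, and $\#F_n\to\infty$. So $\hat\nu_\om$ and $\tilde\nu_\om$ both project to $\nu_\om|_X\otimes\nu_\om|_X$.

By Lemma \ref{noeq}, almost surely $\nu_\om(\bS)=0$ and $\hat\nu_\om$ gives no mass to the exceptional divisor. Thus $\nu_\om$ is a probability measure on $X$ without atoms. By Theorem \ref{drift}, $\nu_\om=m_X$, so $\tilde\nu_\om$ is a lift. By Lemma \ref{liftinv}, it is $G$-invariant. This contradicts Proposition \ref{super}.

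\medskip

\noindent{\bf Part (2).} We saw in the introduction that $\E(\Ga)$ is a union of fibers. So if the claim fails, there are torsion-free discrete groups $\Ga_n$ with $\delta(\Ga_n)\to D$, fixing points $z_n=(\Delta g_n,\Delta g_n')$ with $g_n'g_n^{-1}\notin\Comm(\Delta)$.

The bottom of the spectrum of $\Ga_n\ba\bH^d$ tends to $0$, so there are unit vectors $f_n$ with $\|\nabla f_n\|_2\to0$. Viewed on $\Ga_n\ba G$, they satisfy
$$\|f_n(\cdot\,g)-f_n\|_2\le\dist(o,go)\,\|\nabla f_n\|_2.$$
Hence any limit of images of $f_n^2\,dh$ under equivariant maps is $G$-invariant. Let $\tilde\nu_n$ be the image under $h\mapsto s(z_n)h$, and $\nu_n$ its projection to $X\times X$. There is no $G$-invariant probability measure on $\bS$, so the limits in $\overline X$ of the marginals of $\nu_n$ are carried by $X$. Along a subsequence, then, $\tilde\nu_n$ and $\nu_n$ converge to $G$-invariant probability measures $\tilde\nu$ and $\nu$.

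By Ratner's theorem \cite{Ra}, $\nu$ is a convex combination of $m_X\otimes m_X$ and of the invariant measures on the orbits $Y_c=(\Delta e,\Delta c)G$, $c\in\Comm(\Delta)$. Since $z_nG\cap Y_c=\emptyset$, the measure $\nu_n$ lifts to $\widehat X_c$. A limit of these lifts is $G$-invariant and gives mass $\nu(Y_c)$ to the exceptional divisor. There is no $G$-invariant probability measure on $\bP(\fg)$, so $\nu(Y_c)=0$. Hence $\nu=m_X\otimes m_X$, and $\tilde\nu$ is a $G$-invariant lift. This again contradicts Proposition \ref{super}. \qed

\end{document}
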